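\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Fourier decay in all dimensions]{The Fourier decay exponent of generic hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $n$, the optimal uniform decay exponent of the Fourier transform of smooth measures on a generic hypersurface in $\R^{n+1}$. Apart from eight exceptional dimensions, which we also settle, it is $\frac n2-\frac k6$, where $k$ is the largest integer with $k(k+1)/2\le n$. The analytic input is an oscillatory integral estimate in any number of variables, governed by the minimal exponent of the phase and stable under smooth perturbations. Restriction and Strichartz estimates follow.
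\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the estimate
\begin{equation}\label{decay}
|\mu^\vee(x)|=\Big|\int_\Sigma e^{ix\cdot\xi}\psi(\xi)\,d\sigma(\xi)\Big|\lesssim(1+|x|)^{-s}
\end{equation}
for a generic smooth compact hypersurface $\Sigma\subset\R^{n+1}$ and a smooth density $\psi$ supported away from $\partial\Sigma$. If the Gaussian curvature does not vanish, stationary phase gives $s=n/2$. However, zeros of the curvature cannot in general be removed by perturbing $\Sigma$. For $n=2$, Cuenin--Schippa \cite[Theorem 1.1]{CS} gave an elementary proof of the uniform bound $\lambda^{-1/2-1/l}$ for the phases $v^2\pm u^l+\dots$, $l\le4$, which yields the sharp generic exponent $s=3/4$. Our aim is to find this exponent in every dimension.

Uniform estimates for much more general phases in two variables are due to Karpushkin \cite{Ka} and Ikromov--M\"uller \cite{IM}. Duistermaat \cite{Du} treated simple singularities and Colin de Verdi\`ere \cite{CdV} parabolic ones; this covers generic hypersurfaces with $n\le6$. For integrals with fixed parameters, Arnold \cite{Ar} computed the largest loss $\beta_n$ against the non-degenerate rate in generic $n$-parameter families for $n\le10$. He suggested that $\beta_n\sim\sqrt{2n}/6$; see \cite{Ar2} and \cite[Vol.~II, Chapter 6]{AGV}. These results rest on the classification of singularities, which is not available for large $n$. Gressman \cite{Gr} proved the rate $\frac n2-\frac k6$ at points of corank $k$ under a condition on the third derivatives, and also when $k=n\ge18$ and the cubic term is generic. Special classes of hypersurfaces in higher dimensions were recently treated in \cite{Ch,IT}.

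One obstacle is Varchenko's example \cite{Va}, in which a small perturbation of a real phase worsens the decay. We show that the decay predicted by the \emph{complex} singularity is always stable. It is measured by the minimal exponent $\alpha(f)$, recalled in Section \ref{prelim}. For a weighted homogeneous polynomial with an isolated complex critical point, $\alpha(f)$ is the sum of the weights; for instance, $\alpha(v^2\pm u^l)=\frac12+\frac1l$.

\begin{theorem}\label{osc}
Let $f$ be a real polynomial on $\R^m$ and $s<\alpha(f)$. There are a ball $U$ about $0$ and constants $N,\eta,A>0$ such that
\[
\Big|\int e^{i\lambda g(x)}a(x)\,dx\Big|\le A\lambda^{-s}\|a\|_{C^N}
\]
for all $\lambda\ge1$, $a\in C_c^\infty(U)$ and real smooth $g$ with $\|g-f\|_{C^N(U)}<\eta$.
\end{theorem}

The phase $x_1^2x_2^2$, which produces a logarithm, shows that $s=\alpha(f)$ cannot be allowed in general.

Put $T(k)=k(k+1)/2$, and let $k=k(n)$ be the largest integer with $T(k)\le n$. Define $\beta_n=k/6$, with the following exceptions:
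\[
\begin{array}{c|cccccccc}
n&2&4&5&8&9&13&14&20\\ \hline
\beta_n&1/4&3/8&5/12&13/24&9/16&11/16&17/24&27/32
\end{array}
\]
Let $s_n=\frac n2-\beta_n$. Hypersurfaces carry the $C^\infty$ topology.

\begin{theorem}\label{main}
Let $n\ge1$.
\begin{enumerate}
\item On an open dense class $\mathcal C_n$ of hypersurfaces, \eqref{decay} holds for every $s<s_n$.
\item On a non-empty open class, \eqref{decay} with $\psi=1$ fails for every $s>s_n$.
\item If $n\ge7260$, then \eqref{decay} holds with $s=s_n$ on an open dense class.
\end{enumerate}
\end{theorem}

In particular, Arnold's asymptotics hold for uniform estimates. To our knowledge, neither Theorem \ref{osc} nor the generic exponent in general dimension was known before. The endpoint $s=s_n$ is classical for $n\le6$. We do not decide it for $7\le n<7260$, and the threshold in (3) has not been optimized.

As in \cite{CS}, the decay has the following consequences.

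\begin{corollary}\label{appl}
For $\Sigma\in\mathcal C_n$ and $q>2+2/s_n$,
\begin{equation}\label{ext}
\|(g\psi\,d\sigma)^\vee\|_{L^q(\R^{n+1})}\lesssim\|g\|_{L^2(\Sigma)}.
\end{equation}
On a non-empty open class this fails for all $q<2+2/s_n$. If the graph of $\phi$ over a closed ball belongs to $\mathcal C_n$ and $\chi\in C_c^\infty$ is supported in the interior of the ball, then
\[
\|e^{it\phi(D)}\chi(D)u_0\|_{L^r(\R;L^q(\R^n))}\lesssim\|u_0\|_{L^2},\qquad r,q\ge2,\quad \frac1r+\frac{s_n}q<\frac{s_n}2.
\]
\end{corollary}

\section{Preliminaries}\label{prelim}

In this section we define $\mathcal C_n$ and reduce its genericity to a codimension estimate.

Let $f$ be a complex polynomial, and let $b(z)$ be the local Bernstein--Sato polynomial of $f-f(p)$ at $p$. The \emph{minimal exponent} $\alpha_p(f)$ is the negative of the largest root of $b(z)/(z+1)$. It is $\infty$ at non-critical points, and we set it to $0$ for constant $f$. Write $\alpha=\alpha_0$. Weights $w_i>0$ are normalized so that weighted homogeneous polynomials have degree $1$, and $|w|=\sum w_i$. The \emph{singular points} of a form are those of its projective hypersurface; the form is \emph{smooth} if there are none. We use the following known facts.
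\begin{enumerate}
\item[(M1)] $\alpha_p$ depends only on the analytic germ of the divisor, and does not increase under restriction to a submanifold through $p$ \cite[Theorem E]{MP}.
\item[(M2)] For bounded degree, $\alpha_p(f)$ takes finitely many values \cite{Ly} and is Zariski lower semicontinuous in $(f,p)$ \cite[Theorem E]{MP}. Hence $\alpha$ does not increase when $f$ is replaced by a weighted initial form, and $\alpha_p\ge\alpha_0$ for weighted homogeneous $f$.
\item[(M3)] $\alpha(f(x)+g(y))=\alpha(f)+\alpha(g)$ \cite{Sa,MSS}.
\item[(M4)] At an isolated critical point, $\alpha$ is the least spectral number. In the weighted homogeneous case it equals $|w|$ \cite{AGV,MP}.
\item[(M5)] $-\alpha(f)$ is the largest pole of the distribution $|f-f(0)|^{2z}/\Gamma(z+1)$ near $0\in\C^m$ \cite[Theorem 1.1]{DLY}.
\item[(M6)] A cubic in $\mathbb P^r$ with isolated singularities has at most one point with minimal exponent less than $(r+1)/3$.
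\end{enumerate}
The last fact follows from Steenbrink's theorem \cite{St}: under a deformation, the number of spectral numbers in $(a,a+1]$, summed over the singular points of a fibre, does not increase. Indeed, a general affine equation of the cubic is a deformation of a smooth cubic form in $r$ variables. That form has exactly one spectral number below $(r+1)/3$, namely $r/3$.

A smooth germ with finite Milnor number $\mu$ is equivalent to its Taylor polynomial of any degree $>\mu$, so its minimal exponent is defined. The codimension of the set of germs with Milnor number $>\mu$ tends to infinity with $\mu$; see \cite{To,AGV}. For a critical point in $n$ variables we call $\frac n2-\alpha$ its \emph{index}. For $p\in\Sigma$, let $h_p$ be the height function of $\Sigma$ over its tangent plane at $p$.

\begin{definition}
We say that $\Sigma\in\mathcal C_n$ if every germ $h_p$ has finite Milnor number and index at most $\beta_n$.
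\end{definition}

The class $\mathcal C_2$ contains the compact surfaces considered in \cite{CS}. Let $\mathcal J_m$ be the space of polynomials on $\C^m$ with terms of degrees $3,\dots,N$. Put $\delta(f)=\frac m3-\alpha(f)$, and let $c_m(d)$ be the codimension of the closed set $\{\delta>d\}\subset\mathcal J_m$.

\begin{proposition}\label{codim}
Let $m\ge1$, $j\ge0$, $m+j\ge4$, and let $N$ be large. Then
\[
c_m(j/6)\ge(j+1)m+T(j+1)=T(m+j+1)-T(m),
\]
unless $(m,j)$ is $(3,1)$, $(4,0)$ or $(5,0)$. In these cases
\begin{gather*}
c_3(\tfrac16)\ge7,\quad c_3(\tfrac3{16})\ge8,\quad c_3(\tfrac5{24})\ge9,\\
c_4(0)\ge3,\quad c_4(\tfrac1{48})\ge4,\quad c_4(\tfrac1{24})\ge5,\qquad c_5(0)\ge5,\quad c_5(\tfrac1{96})\ge6.
\end{gather*}
\end{proposition}

We deduce that $\mathcal C_n$ is open and dense. Openness follows from compactness, the semicontinuity of the Milnor number and (M2). For density, consider the $N$-jets of critical points with Milnor number at least $N-1$ or index greater than $\beta_n$. By Thom's transversality theorem, it suffices to show that they form a set of codimension $>n$ for large $N$. This may be checked over $\C$, and only the condition on the index needs attention.

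The jets whose Hessian has corank $m$ have codimension $T(m)$, so we may assume $1\le m\le k$. Eliminating the non-degenerate variables gives a reduced jet $f\in\mathcal J_m$, and the index is $\frac m6+\delta(f)$. This locally defined map is a submersion, because adding a function of the remaining variables adds it to $f$. For $n\ge10$ the claim is therefore Proposition \ref{codim} with $j=k-m$.

For $n\le9$ we quote Arnold's classification \cite{Ar,AGV}. In codimension at most $n$, the simple germs have index at most $\frac16,\frac14,\frac13,\frac38,\frac5{12}$ for $n=1,\dots,5$, and always less than $\frac12$. The other germs are the parabolic and hyperbolic ones (codimension $\ge6$, index $\frac12$), $Q_{10}$ (codimension $8$, index $\frac{13}{24}$), and $Z_{11},Q_{11},S_{11}$ (codimension $9$, indices $\frac8{15},\frac59,\frac9{16}$).

\section{Proof of the oscillatory integral estimate}

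We use a form of the tensor power trick: a high moment of a family of oscillatory integrals is a single oscillatory integral, to which (M1) and (M3) apply.

\begin{proof}[Proof of Theorem \ref{osc}]
We may assume $0<s<\alpha(f)<\infty$.

\emph{Step 1: a fixed phase.} Let $\Phi$ be a non-constant real polynomial with $\Phi(0)=0$, and let $a$ be supported close to $0$. Then $I(\lambda)=\int e^{i\lambda\Phi}a=O(\lambda^{-t})$ for $t<\alpha(\Phi)$. This is classical (cf.\ \cite{Ma}), and we recall the reason.

There is an expansion $I(\lambda)\sim\sum c_{r,l}\lambda^{-r}\log^l\lambda$ with $r>0$ \cite{Ma,AGV}. With $u_z=(\Phi+i0)^z$ we have, for small negative $\Re z$,
\[
\int_0^\infty\lambda^{-z-1}I(\lambda)\,d\lambda=\Gamma(-z)e^{-i\pi z/2}\langle u_z,a\rangle .
\]
So every $r$ that occurs gives a pole of $u_z$ at $-r$. The functional equation $b(z)u_z=P(z)u_{z+1}$ continues $u_z$ holomorphically to $\Re z>-\alpha(\Phi)$. The factor $z+1$ of $b$ causes no pole, since $P(-1)1=b(-1)\Phi^{-1}=0$. Thus $r\ge\alpha(\Phi)$.

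\emph{Step 2: polynomial perturbations.} Fix $s<s'<s''<\alpha(f)$ and $0<\eps<\frac12$ with $m\eps<s'-s$. Choose $N>\max(\deg f,1/\eps,m+2s')$. Let $P$ range over the real polynomials of degree $\le N$, a space of dimension $D$, and put
\[
I(\lambda,P)=\int e^{i\lambda(f+P)}\chi\,dx,\qquad
\Phi(x_1,\dots,x_{2M},P)=\sum_{i=1}^{2M}(-1)^i(f+P)(x_i).
\]
Restricting to $P=0$, we get $\alpha(\Phi)\ge2M\alpha(f)$ from (M1) and (M3). Choose cutoffs $\chi,\omega\ge0$, equal to $1$ near the origin, with small supports depending on $M$. Step 1 gives
\[
\int|I(\lambda,P)|^{2M}\omega(P)\,dP\lesssim\lambda^{-2Ms''}.
\]
Since $|\nabla_PI|\lesssim\lambda$, we have $|I|\ge\frac12|I(\lambda,P_0)|$ on a ball about $P_0$ of radius $\gtrsim|I(\lambda,P_0)|/\lambda$. Hence $|I(\lambda,P_0)|^{2M+D}\lesssim\lambda^{D-2Ms''}$ for small $P_0$. Fixing $M$ large, we obtain $|I(\lambda,P)|\lesssim\lambda^{-s'}$ uniformly for small $P$.

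\emph{Step 3: smooth perturbations.} Let $\chi=1$ on $U$ and $\|a\|_{C^N}=1$. Split $a$ smoothly into $O(\lambda^{m\eps})$ pieces $a_\nu$, supported in balls of radius $\lambda^{-\eps}$ with centres in $U$. Let $g_\nu$ be the Taylor polynomial of $g$ of degree $N-1$ at the centre. Then $g_\nu-f=O(\eta)$. Since $N\eps>1$, the amplitude $b_\nu=a_\nu e^{i\lambda(g-g_\nu)}$ satisfies $|\partial^\gamma b_\nu|\lesssim\lambda^{\eps|\gamma|}$ for $|\gamma|\le N$. Thus
\[
\|\hat b_\nu\|_1\lesssim1,\qquad\int_{|\xi|>\eta\lambda}|\hat b_\nu|\lesssim\lambda^{-(1-\eps)(N-m)}\le\lambda^{-s'}.
\]
For small $\eta$, Step 2 now shows that
\[
\int e^{i\lambda g}a_\nu=(2\pi)^{-m}\int\hat b_\nu(\xi)\,I(\lambda,g_\nu-f+\lambda^{-1}\xi\cdot x)\,d\xi=O(\lambda^{-s'}).
\]
Summing over $\nu$ finishes the proof.
\end{proof}

Conversely, Theorem \ref{osc} yields lower bounds for minimal exponents. For equal weights, part (a) below is due to Park \cite[Theorem 6.1]{Pa}.

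\begin{lemma}\label{cone}
\textup{(a)} If $f$ is weighted homogeneous, then $\alpha(f)\ge\min(|w|,\min_{p\ne0}\alpha_p(f))$.

\textup{(b)} Let $C$ be a cubic form on $\C^m$ with only simple singular points, and let the coordinate $y$ vanish at none of them. If the polynomial $F(y)$ has order $e\ge4$, then $\delta(C+F)\le(1-3/e)\delta(C)$.
\end{lemma}

\begin{proof}
Put $J(\lambda)=\int_{\C^m}e^{i\Re(\lambda f)}a$ for $\lambda\in\C$. For small negative $\Re z$,
\[
\int_\C|\lambda|^{-2z-2}J(\lambda)\,d\lambda=\pi4^{-z}\frac{\Gamma(-z)}{\Gamma(z+1)}\int|f|^{2z}a .
\]
By (M5), if $J=O(|\lambda|^{-2s})$ for all $a$ supported near $0$, then $\alpha(f)\ge s$. By (M3), the real polynomial $\Re(e^{i\vartheta}f)$ has minimal exponent $2\alpha_p(f)$ at $p$.

(a) Split $J$ into weighted dyadic shells of size $r\le1$ and rescale. For $s$ below the stated minimum, Theorem \ref{osc} and compactness bound each piece by $O(r^{2|w|}(1+|\lambda|r)^{-2s})$. The sum is $O(|\lambda|^{-2s})$.

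(b) Let $s<\alpha(C)\le m/3$. In the same way, a small shell $|x|\sim r$ contributes $O(r^{2m}(|\lambda|r^3)^{-2s})$. The shells with $r\le|\lambda|^{\eps-1/e}$ sum to $O(|\lambda|^{-2s-2(m-3s)(1/e-\eps)})$.

The other shells contribute a rapidly decreasing amount. This is clear away from the critical lines of $C$. Near such a line write $C=y^3g(u)$, where $u$ are affine coordinates on projective space. As $g$ is simple, there is a holomorphic vector field $X$ with $Xg=g$. The field $y\partial_y-3X$ maps $C+F$ to $yF'(y)$, so each integration by parts along it gains $(|\lambda|r^e)^{-1}$. Hence $\alpha(C+F)\ge s+(m-3s)/e$, and we let $s\to\alpha(C)$.
\end{proof}

Let $B(z)$ be a polynomial and $l(z)\ne0$ a linear form. At a critical point with $y\ne0$,
\begin{equation}\label{pair}
\alpha_{(z,y)}(B+y^al)=1+\alpha_z(B|_{l=0}).
\end{equation}
To see this, write $B=B|_{l=0}+lQ$ and use $Q+y^a$ as a coordinate in place of $y$.

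\begin{lemma}\label{lin}
Let $B$ be a smooth cubic form on $\C^\rho$, let $l_1,\dots,l_t$ be independent linear forms, and let $a_i\ge2$. Then $\alpha(B+\sum y_i^{a_i}l_i)\ge\frac\rho3+\sum\frac2{3a_i}$.
\end{lemma}

\begin{proof}
We use induction on $t$, starting from (M4). After adding cubes of new variables, we may assume $\rho\ge2t$. At a non-zero critical point the set $I=\{i:y_i\ne0\}$ is non-empty. By \eqref{pair} and (M2), the minimal exponent there is at least $|I|$ plus that of $B+\sum_{i\notin I}y_i^{a_i}l_i$ restricted to $\{l_i=0,\ i\in I\}$.

Since $\nabla B$ is a finite map, this restriction of $B$ has a critical set of dimension at most $|I|$. On a general subspace of further codimension $|I|$ it is smooth, and the remaining $l_i$ are independent. Induction gives the lower bound $|I|+\frac{\rho-2|I|}3+\sum_{i\notin I}\frac2{3a_i}$, which suffices by Lemma \ref{cone}(a).
\end{proof}

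\section{Proof of the codimension estimate}

Suppose that an irreducible component $Y$ of $\{\delta>d\}$ has codimension $c$ smaller than claimed in Proposition \ref{codim}. We take $N\ge c+6$. The set $Y$ is closed and invariant under $GL_m\times\C^*$. So it contains the weighted initial forms of its members, and their restrictions to linear subspaces, viewed as functions on $\C^m$.

Let $Y_0\subset Y$ be the set of cubic parts, let $c_0$ be its codimension among cubic forms, and put $c'=c-c_0$. For $B\in Y_0$, each component of the fibre of $Y$ over $B$ contains $B$ and has codimension at most $c'$ among the polynomials with cubic part $B$. Let $C$ be a general member of $Y_0$, let $\sigma$ be the dimension of its critical set in $\C^m$, and put $\rho=m-\sigma$. On a general subspace of dimension $\rho$ the form $C$ is smooth, so $d<\delta(C)\le\sigma/3$.

We often use the following dimension count.
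\begin{enumerate}
\item[(T)] Let $X$ be closed and irreducible of codimension $e$ in an affine space, and let $G\in X$. If $L$ is a linear space of dimension $>e$, then $G+F\in X$ for some non-zero $F\in L$. We call $L$ a \emph{test space}.
\end{enumerate}

\subsection{Lower bounds for $c_0$ and $c'$}

\begin{lemma}\label{kappa}
If $\sigma\ge2$, then $c_0\ge\binom{\sigma+2}3+(2\sigma-3)\rho$. If $\sigma=2$ and $C$ is singular along an irreducible curve other than a line, then $c_0\ge2m-1$. Both statements hold for any irreducible family $Y_0$ of cubic forms.
\end{lemma}

\begin{proof}
An irreducible cone of dimension $\tau\ge2$ spanning $\C^t$ imposes at least
\[
h(\tau,i)=\binom{\tau+i-1}i+(t-\tau)\binom{\tau+i-2}{i-1}
\]
conditions on forms of degree $i$. This is the classical bound $(t-1)i+1$ for curves, extended by general hyperplane sections.

Let $S$ be a $\sigma$-dimensional component of the critical set. First fix its span $\{z=0\}=\C^t$, and write $C=C_0(y)+\sum_{i\le m-t}z_ig_i(y)+O(|z|^2)$. Let $S'\supset S$ be a component of the critical set of $C_0$, of dimension $\sigma+a$.

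The forms $C_0$ having such a spanning component have codimension at least $h(\sigma+a,3)$, by Terracini's argument. Namely, take a general member of an irreducible family of them and a general $p\in S'$. By generic smoothness, every tangent vector $\dot C_0$ lifts to a motion of $(C_0,p)$. Differentiating $C_0(p)=0$ gives $\dot C_0(p)=0$.

Next intersect $S'$ with the quadrics $g_i=0$ one at a time, always keeping a component that contains $S$. We end at $S$, so the dimension drops exactly $a$ times. In each of the other $e=m-t-a$ steps, $g_i$ lies in one of finitely many subspaces of codimension at least $h(\sigma,2)$ determined by the earlier choices.

Finally let the span vary, and put $b=t-\sigma-a$, so that $\rho=2a+b+e$. We get
\begin{align*}
c_0&\ge h(\sigma+a,3)+e\,h(\sigma,2)-t(a+e)\\
&=\binom{\sigma+2}3+\sum_{i=1}^a\big[T(\sigma+i)-\sigma-2i+1\big]\\
&\qquad+b\big[T(\sigma+a)-a\big]+e\big[T(\sigma-1)+(a+b)(\sigma-1)\big].
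\end{align*}
The first two brackets are at least $T(\sigma)\ge2(2\sigma-3)$, and the last is at least $2\sigma-3$. If $\sigma=2$ and $a+b\ge1$, the total is at least $4+(4a-1)+3b+2e\ge2m-1$.
\end{proof}

A \emph{level} is a number $1/e$ with $e\ge4$ an integer, or $2/(3a)$ with $a\ge3$ odd. The two kinds never coincide.

\begin{lemma}\label{peel}
There are levels $\theta_1\le\dots\le\theta_\sigma$ with $\sum(\frac13-\theta_i)>d$ and $c'\ge K+K'$, where
\[
K=\sum_{i=1}^\sigma t_i\binom{i+2}3,\qquad K'=\sum_{a\ge3\ \mathrm{odd}}\rho_a\binom{r_a+a-1}a .
\]
Here $t_i=\#\{e\ge4:1/e>\theta_i\}$, $r_a=\#\{i:\theta_i<\frac2{3a}\}$, and
\[
\rho_a=\rho-\#\{i:\theta_i\ge\tfrac2{3a},\ 1/\theta_i\notin\Z\}\ge0 .
\]
\end{lemma}

\begin{proof}
Let $B(z)\in Y_0$ be a smooth restriction of $C$ to $\C^\rho$, and let $y_1,\dots,y_\sigma$ be the other coordinates. We carry along a weighted homogeneous polynomial $G(z,y_{r+1},\dots,y_\sigma)$, a space $\Lambda$ of linear forms in $z$, and a level $\theta$. Initially $G=B$, $r=\sigma$, $\theta=\frac14$, and $\Lambda$ consists of all linear forms.

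Let $A_{1/e}$ be the space of forms of degree $e$ in $y_1,\dots,y_r$. Let $A_{2/(3a)}$ be spanned by the products of such forms of degree $a$ with elements of $\Lambda$. Let $A\subset\mathcal J_m$ be the sum of these spaces over the levels $\le\theta$, and let $X$ be a component of $Y\cap(G+A)$ of least codimension. Initially this codimension is at most $c'$. There are two cases.

If the projection of $X$ to $A_\theta$ is zero, pass to the next smaller level. The codimension drops by $\dim A_\theta$.

Otherwise use that $X$ is invariant under $GL_r$ and under the weighted dilations which fix $G$ and give $y_1,\dots,y_r$ the weight $\theta$. Passing to limits, we find $G+u\in X$, where $u\ne0$ is a multiple of $y_r^e$, or $u=y_r^al$ with $l\in\Lambda$. Put $\theta_r=\theta$, replace $G$ by $G+u$ and $r$ by $r-1$, and, if $l$ occurs, replace $\Lambda$ by a complement of $l$. The new affine space lies in the old one and meets $X$, so the codimension does not increase.

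Passing a level $1/e$ costs at least $\binom{r+3}4=\sum_{i\le r}\binom{i+2}3$, so the process reaches $r=0$. The total cost is at least $K+K'$. The final $G$ lies in $Y$, and $\alpha(G)\ge\frac\rho3+\sum\theta_i$ by Lemma \ref{lin} and (M3).
\end{proof}

\subsection{The case $j\ge2$}

Lemma \ref{peel} gives $j\le2\sigma-1$, so $\sigma\ge2$. Put $x=2j-\sigma$. Since $1/\theta_i\le4+t_i$ and $\sum_{i\ge1}\binom{i+2}3^{-1}=\frac32$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\frac x{12}<\sum_i\frac{t_i}{4(4+t_i)}\le\sum_i\frac{\sqrt{t_i}}{16}\le\frac1{16}\sqrt{\frac{3K}2}.
\end{equation}
Thus $K>\frac{32}{27}x^2$ if $x>0$. We first treat two pairs separately.

\textbf{Case 1:} $(\sigma,j)=(2,2)$. As $c_0\ge m+2$, we need $c'\ge2\rho+8$. We have $\theta_1+\theta_2<\frac13$.
\begin{itemize}
\item If $\theta_2=\frac14$, then $K\ge9$ and $K'\ge3\rho$.
\item If $\theta_2=\frac29$, then $K\ge10$ and $K'\ge2(\rho-1)$.
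\item If $\theta_2\le\frac15$, then $K\ge8$ and $K'\ge4\rho$.
\end{itemize}

\textbf{Case 2:} $(\sigma,j)=(3,2)$. Here $c_0\ge3m+1$, so $c'\le4$. With $B$ as in the last proof, take a component $X$ of $Y\cap\{B+h(y_1,y_2,y_3)\}$, where $h$ has order at least $4$. Non-reduced ternary quartics have codimension $7$, so some member of $X$ has a reduced quartic part. Hence $B+F(y_2,y_3)\in X$ for a smooth binary quartic $F$. Apply (T) with the span of $y_1^4,y_1^5,y_1^4y_2,y_1^4y_3,y_1^6$. By (M4), \eqref{pair} and Lemma \ref{cone}(a), the possible initial forms have $\alpha\ge\frac\rho3+\frac12+\frac16$. So $\delta\le\frac13$, a contradiction.

\textbf{Case 3:} all other pairs. Let $D=\max(j+4-2\sigma,0)\le3$. If $D>0$, then $\theta_1<\frac{4-D}{6\sigma}\le\frac2{3(2D+1)}$. Therefore $K'\ge D(\rho-\sigma+1)$. By Lemma \ref{kappa}, it suffices to show $K\ge R$, where
\begin{align*}
R&=(j+1)\sigma+T(j+1)-\tbinom{\sigma+2}3+D(\sigma-1)\\
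&=\tfrac18x^2+\tfrac34(\sigma+1)x-E+D(\sigma-1),\qquad E=\tbinom{\sigma+2}3-\tfrac18(\sigma+2)(5\sigma+4).
\end{align*}
Let $\sigma\ge4$, so that $E>0$. If $x\le0$, then $D=0$ and $R<0$. If $x>0$, then
\[
K-R>x\big(x-\tfrac34(\sigma+1)\big)+E-D(\sigma-1).
\]
For $D>0$ we have $x=3\sigma-8+2D\ge\sigma-1$ and $x-\frac34(\sigma+1)\ge D$, so the right side is positive. For $D=0$ it is non-negative if $\sigma\ge5$, since then $E\ge\frac9{64}(\sigma+1)^2$, and also if $\sigma=x=4$.

The remaining pairs are $(2,3),(3,4),(3,5),(4,3),(3,3)$, with $R=17,24,35,6,14$. The first three follow from $K>\frac{32}{27}x^2$. For the last two, recall that $t_1\ge t_2\ge\dots$ and $K=t_1+4t_2+10t_3+\dots$. If $K\le5$, the first sum in \eqref{cs} is at most $\frac5{36}<\frac2{12}$. If $K\le13$, then $t_3=0$, $t_2\le2$ and $t_1\le13-4t_2$, and the sum is less than $\frac3{12}$. Both contradict \eqref{cs}.

\subsection{The case $j=1$}

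Now $m\ge3$, $d\ge\frac16$ and $c\le2m+2$. By Lemma \ref{kappa}, $\sigma\le2$. Let $B(z)\in Y_0$ be the restriction of $C$ to a general hyperplane $y=0$. It has finitely many singular points. No member of $Y$ has $\alpha\ge\alpha_*:=\frac{m-1}3+\frac16$.

\textbf{Case 1:} $\sigma\le1$. Then $B$ is smooth. By Lemma \ref{lin}, the test space $\{y^2l(z)\}$ gives $c_0\ge m-1$, and the test space
\begin{equation}\label{test}
\{ty^4+y^3l(z)+t'y^5+y^4l'(z)\}
\end{equation}
gives $c'\ge2m$. So $c\ge3m-1$, which suffices unless $m=3$ and $d=\frac5{24}$. In that case we may add $y^7$ to \eqref{test}, since $\frac13-\frac17<\frac5{24}$.

For the other cases we need two counts. A cubic singular along a line has the form $wq(x)+w'q'(x)+P(x)$ with $x\in\C^{m-2}$, and these cubics have codimension at least $m+2$. Call the line \emph{degenerate} if $\det(wq+w'q')\equiv0$. Pairs of symmetric $r\times r$ matrices with this property have codimension $r+1$ \cite{Wa}. So a degenerate line forces $c_0\ge2m+1$. A non-degenerate line gives a node of $B$, with minimal exponent $\frac{m-2}2$.

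\textbf{Case 2:} $\sigma=2$, $m\ge4$ and $\alpha(B)\ge\frac{m-1}3$. Fix a linear form $l$ which is a regular value of $\nabla B$ and vanishes at no singular point of $B$. Test with the span of $y^4,y^3l,y^5,y^4l,y^6$.

The initial forms without $l$ have $\alpha\ge\alpha_*$ by (M3). The others are $B+ty^3l$ and $B+ty^4l+t'y^6$ with $t\ne0$. At a critical point with $y\ne0$ their $z$-Hessian is invertible, so the minimal exponent is at least $\frac{m-1}2$. At a non-zero critical point with $y=0$ they are equivalent to $B+y^3$ or $B+y^4$. Lemma \ref{cone}(a) gives $\alpha\ge\alpha_*$ again, and so $c'\ge5$.

Thus $m+2\le c_0\le2m-3$. It follows that $m\ge5$ and that all singular curves of $C$ are non-degenerate lines. So $B$ has only nodes. We claim that $\alpha(B+y^al)\ge\alpha_*$ for $a=3,4$ and \emph{every} $l\ne0$. Then \eqref{test} gives $c'\ge2m$, a contradiction.

At the nodes we have $\frac{m-2}2\ge\alpha_*$. By \eqref{pair} and Lemma \ref{cone}(a), it remains to show $\alpha(B')\ge\alpha_*-1$ for $B'=B|_{l=0}$. Write $B=B'+lQ$. A positive-dimensional component of the singular locus of $B'$ meets $Q=0$, and only at nodes of $B$. It is therefore a curve. The Hessian of $B'$ has rank at least $m-4$ at these nodes, hence at a general point of the curve. So a general hyperplane section of $B'$ has only nodes, and
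\[
\alpha(B')\ge\min\big(\tfrac{m-3}3,\tfrac{m-4}2\big)\ge\alpha_*-1 .
\]

\textbf{Case 3:} $\sigma=2$, $m\ge4$ and $\alpha(B)<\frac{m-1}3$. By Lemma \ref{cone}(a) and (M6), exactly one singular point of $B$ has minimal exponent below $\frac{m-1}3$. The points in which a general hyperplane meets an irreducible singular curve of $C$ all have the same exponent. So this point comes from a line, which must be degenerate, and $c_0\ge2m+1$. Lemma \ref{peel} gives $c'\ge1$. Hence $c_0=2m+1$ and $c'=1$.

Consequently $(q,q')$ is general in a component of the variety of singular pairs, and $P$ is general. The pencil has corank one, since adding $\eps wl^2$ with $l$ general raises its rank by one. So the point of $B$ is of type $A_2$, with exponent $\frac{m-3}2+\frac13$. This forces $m=4$. Then $q,q'$ are multiples of one square, and $Y_0$ contains all cubics $x^2y+P(x,z)$, in particular $x^2y+z^3$.

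\textbf{Case 4:} $\sigma=2$, and either $m=3$ or the situation just reached. For $m=3$ the form $C$ is equivalent to $x^3$ or $x^2y$. If it is $x^3$, then $c_0=7$. Lemma \ref{peel} gives $c'\ge1$, and $c'\ge2$ for $d=\frac5{24}>\frac1{12}+\frac19$, as required.

There remain $G=x^2y$ with $m=3$, $c_0=5$, and $G=x^2y+z^3$ with $m=4$, $c_0=9$. In both, $c'\le3$. Let $u$ be the last coordinate, and let $X$ be a component of $Y\cap\{G+h(x,y,u)\}$, where $h$ has order at least $4$. For some member of $X$ the quartic part of $h(0,y,u)$ is non-zero. A substitution $u\mapsto u+ty$ and a weighted dilation give $G+t'y^4\in X$ with $t'\ne0$.

Test with the first $c'+1$ of the monomials $u^4,u^3x,u^5,u^4y$. By (M4), \eqref{pair} and Lemma \ref{cone}(a), the corresponding initial forms have $\delta\le\frac18,\frac16,\frac7{40},\frac3{16}$. Thus $c'\ge2$, and $c'\ge4$ if $d\ge\frac3{16}$. These are the required bounds.

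\subsection{The case $j=0$}\label{jzero}

Now $m\ge4$ and $c\le m$, so $C$ has isolated singular points by Lemma \ref{kappa}. At such a point write $C=wq(z)+P(z)$. Let $v$ be the corank of $q$, let $P'=P|_{\ker q}$, and let $b=\frac{m-1}2-\alpha(q+P)$ be the index of the point. By Lemma \ref{cone}(a), (M2) and (M3),
\begin{equation}\label{loc}
\delta(C)\le\max\big(0,\max b-\tfrac{m-3}6\big),\qquad b\le\tfrac v2-\alpha(P').
\end{equation}
An invariant condition of codimension $\ell$ on $(q,P)$ defines a set of cubics of codimension at least $\ell+1$. So only conditions with $\ell<c_0\le m$ are met. Corank $v$ has codimension $T(v)$.

If $m\ge6$, we show $b\le\frac{m-3}6$, which contradicts $\delta(C)>0$. For $v\le1$ we have $b\le\frac12$. For $v\ge3$, let $\tau$ be the dimension of the critical set of $P'$. By Lemma \ref{kappa} (trivially if $\tau\le1$), $T(v)+\binom{\tau+2}3\le m-1$. Hence
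\[
6b\le v+2\tau\le T(v)+\tbinom{\tau+2}3-2\le m-3 .
\]
For $v=2$ there are three possibilities.
\begin{itemize}
\item $P'$ has two distinct linear factors. Then $b\le\frac12$.
\item $P'$ is a non-zero cube ($\ell=5$). Then $b\le\frac23$. If $m=6$, no further condition is met, so the point is $E_6$ and $b=\frac5{12}$.
\item $P'=0$ ($\ell=7$). Then $m\ge8$ and $b\le1$. If $m=8$, the quartic term obtained by completing the squares is non-zero, so $b\le\frac34$.
\end{itemize}

Let $m=4$ or $5$. A point of corank two is $D_4$ ($\ell=3$, $b=\frac13$) or $D_5$ ($\ell=4$, $b=\frac38$). At a point of corank one write
\[
q+P=q(x)+ty^3+y^2l(x)+yQ(x)+P_0(x),
\]
and let $\nabla q(\xi)=-l$. Eliminate $x$. The conditions $t=0$, $q(\xi)=0$, $Q(\xi)=0$ successively remove the terms $y^3,y^4,y^5$. Here $\xi\ne0$, because the point is isolated. The coefficient of $y^6$ is then $P_0(\xi)$ plus an expression independent of $P_0$. These are successive non-trivial conditions, so the point is $A_r$ with $r\le c_0$, and $b=\frac12-\frac1{r+1}$.

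For $m=4$, \eqref{loc} now gives $c_0\ge3$, with $\delta(C)\le\frac1{12}$ if $c_0=3$ and $\delta(C)\le\frac16$ if $c_0=4$. For $m=5$ it gives $c_0=5$ and $\delta(C)\le\frac1{24}$. Test over $C$ with $y^4,\dots,y^{4+c'}$ for a general linear form $y$. Lemma \ref{cone}(b) yields $d<\frac{c'+1}{c'+4}\delta(C)$. So $d<\frac1{48},\frac1{24},\frac1{96}$ for $(m,c)=(4,3),(4,4),(5,5)$, respectively. This completes the proof of Proposition \ref{codim}. \qed

\section{Applications}

\subsection{Generic decay}

We prove Theorem \ref{main}(1). Let $\Sigma\in\mathcal C_n$, $s<s_n$ and $p\in\Sigma$. In suitable smooth coordinates, $h_p$ is a polynomial with $\alpha\ge s_n$. If $x/|x|$ is close to a unit normal at $p$, the phase $\xi\cdot x/|x|$ is, up to a constant, a small perturbation of $\pm h_p$. So Theorem \ref{osc} applies near $p$. For the other directions the phase is non-stationary on a smaller neighbourhood of $p$. A finite partition of unity gives \eqref{decay}. \qed

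\subsection{Restriction and Strichartz estimates, and sharpness}

By Greenleaf's theorem \cite{Gl}, decay of order $s$ implies \eqref{ext} for $q\ge2+2/s$. The Strichartz estimates follow from the kernel bound $(1+|t|)^{-s}$ and \cite[Theorem 1.2]{KT}. It remains to find an open class on which \eqref{ext}, with $\psi=1$, fails for $q<2+2/s_n$. By Greenleaf's theorem, this also proves Theorem \ref{main}(2).

We choose a weighted homogeneous $f_0$ in $k$ variables $y_1,\dots,y_k$, with weights in $[\frac14,\frac38]$ and $\frac k2-|w|=\beta_n$. Let $\nu$ count the cubic monomials of weight $<1$, and let $\nu'$ count the pairs with $w_i<w_j$. For non-exceptional $n$ take $f_0=\sum y_i^3$, so that $\nu=\nu'=0$. Otherwise, renaming the variables, take
\[
\begin{array}{c|l|cc}
n&f_0&\nu&\nu'\\ \hline
2&u^4&1&0\\
4&u^4+uv^2&2&1\\
5&u^4+y^3&3&1\\
8&u^4+uv^2+y^3&5&3\\
9&u^4+uv^2+vz^2&6&3\\
13&u^4+u(v^2+t^2)+vz^2&8&5\\
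14&u^4+uv^2+y^3+z^3&9&5\\
20&u^4+u(v^2+t^2)+vz^2+zy^2&14&9
\end{array}
\]
In all cases $T(k)+\nu-\nu'\le n$. By inspection, the polynomials $\partial_jf_0$ and $y_i\partial_jf_0$ with $w_i<w_j$ are linearly independent. Hence, modulo the Jacobian ideal and terms of weight $\ge1$, the polynomials in $y$ are spanned by $1$, the $y_i$, and $n-k$ monomials $\phi_i$ of degree at least $2$. Put
\[
h(x,y)=f_0(y)+\sum_{i=1}^{n-k}(x_i+\phi_i(y))^2 .
\]
Give each $x_i$ the weight $\frac12$, so that the weights add up to $s_n$. Let $F$ be the ideal spanned by the monomials of weight $\ge1$. It contains $h$, all quartic monomials, and the product of any first derivative of $h$ with a quadratic monomial.

Every polynomial is affine modulo $F$ and the Jacobian ideal of $h$. Consider the map sending an affine transformation $A$ to the Taylor series of $h\circ A$ modulo $F$ and affine functions. By the preceding remarks it vanishes at the identity and is a submersion there. By the implicit function theorem, the corresponding map for any $\tilde h$ close to $h$ also has a zero.

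Take a closed hypersurface containing a piece of the graph of $h$ around the origin. Then, for small $\eps$, every nearby hypersurface has a cap of measure $\sim\eps^{s_n}$ inside a box of volume $\sim\eps^{s_n+1}$. Knapp's example, the indicator function of this cap, shows that \eqref{ext} requires $s_n-(s_n+1)/q\ge s_n/2$. This proves Corollary \ref{appl} and Theorem \ref{main}(2). \qed

\subsection{The endpoint}

We prove Theorem \ref{main}(3), so now $k\ge120$. Call a cubic form $C$ on $\C^m$, $m\le k$, \emph{tame} if $\alpha_p(C)>\frac m2-\frac k6$ for all $p\ne0$. If $C$ is tame and $m<k$, Lemma \ref{cone}(a) gives the same inequality at $p=0$.

We claim that the forms which are not tame have codimension at least $T(k+1)-T(m)$. At an offending point, \eqref{loc} gives a form $P'$ in $v_1<m$ variables of index at least $\frac k6-\frac12$. Either $v_1\ge k-3$, or Lemma \ref{cone}(a) provides a singular point of $P'$ at which we can repeat the step. We obtain $m>v_1>\dots>v_t=v\ge0$ with $t\ge1$ and $3t+v\ge k$. As in Subsection \ref{jzero}, such a chain has codimension at least $\sum T(v_i)$. Moreover,
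\[
T(m)+\sum_iT(v_i)\ge\sum_{i=0}^tT(v+i)\ge\tfrac12(t+1)\big(v+\tfrac t2\big)^2\ge\tfrac12(k+2)^2 .
\]
For the last step use $v+\frac t2\ge\max(k-\frac{5t}2,\frac t2)$. By log-concavity it suffices to check $t=1$ and $t\ge k/3$, and both are immediate for $k\ge120$. The claim follows.

In particular, the cubic forms on $\C^k$ with a non-tame restriction to some subspace of dimension $m\le k$ have codimension at least $T(k+1)-T(m)-m(k-m)\ge k+1$. By transversality, there is an open dense subclass of $\mathcal C_n$ with two properties. The reduced cubic form of every $h_p$ is tame, and at points of corank $k$ so are all its restrictions to subspaces. At points of corank $<k$ we then have $\alpha(h_p)>s_n$, and Theorem \ref{osc} applies with $s=s_n$.

At a point of corank $k$, with reduced cubic form $C$, we rescale dyadically in the manner of Duistermaat \cite{Du}. Stationary phase in the non-degenerate variables gives a factor $\lambda^{-(n-k)/2}$. It leaves an integral over a small ball in $\R^k$ with a uniformly smooth amplitude and phase $g$, where $D^3g$ is close to $D^3C$. We must bound this integral by $\lambda^{-k/3}$.

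Tameness implies $D^2C(y)\ne0$ for $y\ne0$. So, if $y_0$ minimizes $|D^2g|$ on the closed ball,
\[
|D^2g(y)|\gtrsim|D^2g(y_0)|+|y-y_0|.
\]
Let $r_0=\max(|D^2g(y_0)|,\lambda^{-1/3})$. Decompose the integral into the ball $|y-y_0|\lesssim r_0$ and dyadic shells of radius $r\ge r_0$. If $r_0=\lambda^{-1/3}$, bound the central piece by its volume. On every other piece,
\[
r^{-3}\big(g(y_0+ru)-g(y_0)\big)=C(u)+Q(u)+L(u)+\text{a small smooth error},
\]
where $L$ is linear, $Q$ is a bounded quadratic form, and the Hessian has norm $\gtrsim1$.

If $L$ is large, the phase is non-stationary. Otherwise $(Q,L,u)$ lies in a compact set, depending only on $C$, on which the Hessian of $C+Q$ has a kernel $V$ of dimension $m<k$. There
\[
\alpha_u(C+Q+L)\ge\tfrac{k-m}2+\alpha(C|_V)>\tfrac k3 .
\]
By Theorem \ref{osc} and compactness, there is $s>k/3$ such that each piece is $O(r^k(\lambda r^3)^{-s})$. The sum over dyadic $r\ge\lambda^{-1/3}$ is $O(\lambda^{-k/3})$. \qed

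\end{document}
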